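\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notn}[equation]{Convention}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{exa}[equation]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\CC}{CC}
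\DeclareMathOperator{\SSupp}{SS}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hm}{H}

\title{Kernels for equivalences of constructible derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove an analogue of Orlov's representability theorem for constructible sheaves.
Every exact equivalence between the constructible derived categories of smooth projective complex varieties of dimension at least two is an integral transform, up to an equivalence which preserves skyscrapers and covers an isomorphism of schemes.
As applications we show that the cotangent bundles become $K$-equivalent after a field automorphism, and we reconstruct all surfaces and all complete intersections from the triangulated category alone.
\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be smooth connected projective complex varieties, let $\EE$ be a field of characteristic zero, and write $\D(X)=\D^{\mathrm b}_{\mathrm c}(X;\EE)$ for the derived category of algebraically constructible sheaves on $X(\C)$.
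Equivalences between such categories have two evident sources.
First, a \emph{kernel} $K\in\D(X\times Y)$ defines the integral transform $\Phi_K=\pr_{Y*}(K\otimes\pr_X^*-)$, which is an equivalence if $K$ is invertible for the composition of kernels.
Second, an equivalence $\Theta:\D(X)\to\D(X')$ may \emph{cover} an isomorphism of schemes $\iota:X\to X'$, not necessarily over~$\C$.
By this we mean that $\Theta(\delta_x)\cong\delta_{\iota(x)}$ for all skyscraper sheaves~$\delta_x$.
In this article we show that these two sources account for all equivalences.

\begin{thrm}\label{thm:main}
Let $\Phi:\D(X)\to\D(Y)$ be an $\EE$-linear exact equivalence, and assume $\dim X\geq2$.
Then there are a smooth projective complex variety~$X'$, an equivalence $\Theta:\D(X)\to\D(X')$ covering an isomorphism of schemes $X\cong X'$, and an invertible kernel $K\in\D(X'\times Y)$ such that
\[
\Phi\cong\Phi_K\circ\Theta .
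\]
\end{thrm}

Here $\Phi$ need not respect a tensor product, a t-structure or an enhancement, and nothing is assumed about the geometry of~$X$.
The variety $X'$ is the conjugate of $X$ by an automorphism of~$\C$.
The factor $\Theta$ preserves stalks and costalks, hence supports and both the standard and the perverse t-structure.
It cannot be omitted, since for $\EE=\C$ every automorphism of $\C$ occurs (Remark~\ref{rmk:RH}).
The assumption on the dimension is necessary too: for a curve, $\D(X)$ depends only on the genus.

\medskip
Theorem~\ref{thm:main} is the counterpart of Orlov's \textbf{representability} theorem for coherent sheaves~\cite{Or}.
Orlov's proof has no analogue here.
The category $\D(X)$ has no generator, and the objects $\delta_x$ have no self-extensions, so their deformation theory does not see that they move.
We must first prove that the objects $\Phi(\delta_x)$ form an algebraic family at all, and this is only true after changing the complex structure of~$X$.

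\medskip
Our motivation is a question on \textbf{reconstruction}.
Gallauer~\cite{Ga} classified the thick tensor ideals of $\D(X)$ and recovered the Zariski space of $X$ from the tensor triangulated category.
Koll\'ar--Lieblich--Olsson--Sawin~\cite{KLOS} had recovered that space from the abelian category of constructible sheaves, and had proved that it determines the scheme.
Gallauer asks in~\cite[Remark~5.24]{Ga}, with the theorem of Bondal--Orlov~\cite{BO} in mind, how much of $X$ the triangulated category remembers without its tensor product, and what its autoequivalences are.
(For a related question on graphs and surfaces see~\cite{Ha}.)
Some information is lost: the Radon transform gives an equivalence between two threefolds of which exactly one is Fano (Example~\ref{exa:radon}).
What always survives is the cotangent bundle, up to $K$-equivalence.

\begin{thrm}\label{thm:cotangent}
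In the situation of Theorem~\ref{thm:main} there is a birational map
\[
\chi:T^*X'\dashrightarrow T^*Y
\]
which commutes with scaling, preserves the Liouville forms, and whose closed graph is proper over both $T^*X'$ and~$T^*Y$.
\end{thrm}

Such a map is an isomorphism in codimension one.
Hence $X'$ and $Y$ have the same fundamental group, the same Picard group, and the same graded Poisson algebra $\bigoplus_k\Hm^0(\Sym^kT)$.
One may read Theorem~\ref{thm:cotangent} as a global converse to the quantization of contact transformations by Kashiwara--Schapira~\cite[Chapter~VII]{KS}.
It turns reconstruction into a problem of birational geometry, which we solve in the following cases.

\begin{thrm}\label{thm:reconstruction}
Let $\dim X\geq2$ and assume one of the following:
\begin{enumerate}[(a)]
\item $X$ is a surface;
\item $X$ is a complete intersection in projective space;
\item $X$ has Picard number one and its tangent bundle is not big;
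\item $X$ is not uniruled.
\end{enumerate}
If $\D(X)\simeq\D(Y)$ as $\EE$-linear triangulated categories then $X\cong Y$ as schemes.
\end{thrm}

We do not classify the maps $\chi$ in general, nor the autoequivalences covering the identity.

\bigskip
The plan of the article is the following.
In Section~\ref{sec:families} we show that the objects $\Phi(\delta_x)$, which play the role of the point objects of~\cite{BO}, are stable under isotopies and nearby cycles.
In Section~\ref{sec:representability} we identify their parameter space with a conjugate of~$X$, using the topological reconstruction theorem of Castle--O'Gorman~\cite{CO}.
We then obtain the kernel from a theorem of Nori~\cite{No} and Gallauer's classification of tensor ideals.
Theorems~\ref{thm:cotangent} and~\ref{thm:reconstruction} are proved in Section~\ref{sec:reconstruction}.

\section{Families of points}\label{sec:families}

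We introduce algebraic families of the objects $\Phi(\delta_x)$ in Section~\ref{sec:basic}, construct one in Section~\ref{sec:isotopies}, and study their degenerations in Section~\ref{sec:limits}.

\subsection{Definition and basic properties}\label{sec:basic}

\begin{notn}
Varieties are complex, points are closed points, and topological terms refer to the Zariski topology unless we say otherwise.
Functors are derived, and $\Hom^*$ is the sum of the $\Hom$ groups over all shifts.
On a smooth variety we put $F^\vee=\sHom(F,\EE)$.
We write $\Supp F$ for the constructible set where the stalk of $F$ is non-zero.
At a general point of each component of its closure, stalk and costalk differ by a shift.
Thus $F$ vanishes on an open set as soon as all its costalks there vanish.
\end{notn}

\begin{notn}\label{notn:trivial}
For a variety $S$ we denote the projections of $S\times Y$ by $\pr:S\times Y\to S$ and $a:S\times Y\to Y$.
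For $F\in\D(S\times Y)$ we write $F_s$ and $F^!_s$ for its $*$- and $!$-restriction to $\{s\}\times Y$, and $F\otimes L$ for $F\otimes\pr^*L$.
A morphism of bases and its product with $Y$ get the same name.

A finite partition $\Sigma$ of $S\times Y$ into locally closed subsets is \emph{locally trivial} if, analytically locally on~$S$, a homeomorphism over $S$ carries it to a product partition.
Every $\Sigma$ is locally trivial over a smooth dense open subset of~$S$, by Whitney stratification and Thom's isotopy lemma~\cite{Ve}.
A complex is \emph{$\Sigma$-constructible} if its total cohomology sheaf is locally constant of finite rank on each piece.
Over a trivializing ball, such complexes are pulled back from a fibre~\cite[Proposition~2.7.8]{KS}, so restriction to any fibre is an equivalence.
We can therefore \emph{transport} $\Sigma_s$-constructible complexes along paths in~$S$.
We call $F$ locally trivial if $S$ is smooth and $F$ is constructible for a locally trivial partition.
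In that case $(F\otimes L)^!_s\cong F_s\otimes i_s^!L$ for all $L\in\D(S)$.
\end{notn}

\begin{notn}
Until the end of Section~\ref{sec:representability} we fix $\Phi$ as in Theorem~\ref{thm:main}, with quasi-inverse~$\Psi$, and set
\[
n=\dim X,\qquad P_x=\Phi(\delta_x),\qquad O=\Phi(\EE_X).
\]
The thick subcategory $\gen{P_x}$ consists of the finite sums of shifts of~$P_x$.
The \emph{location} of $G\in\D(Y)$ is
\[
\loc(G)=\Supp(\Psi G)=\{x\in X\mid\Hom^*(G,P_x)\neq0\}.
\]
\end{notn}

\begin{lem}\label{lem:lisse}
We have $\dim Y=n$, and the cohomology sheaves of $O$ are locally constant.
\end{lem}
\begin{proof}
Verdier duality on $X$ gives an isomorphism, natural in $G\in\D(Y)$,
\begin{equation}\label{eq:serre}
\Hom(G,O[2n])\cong\Hom(O,G)^*.
\end{equation}
Let $d=\dim\Supp O$ and let $y$ be a general point of a $d$-dimensional component.
Then $i_y^!O\cong O_y[-2d]$, while \eqref{eq:serre} for the shifts of $\delta_y$ gives $i_y^!O\cong O_y[-2n]$.
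So $n=d\leq\dim Y$, and $n=\dim Y$ by symmetry.

By Verdier duality on~$Y$, \eqref{eq:serre} is now a natural isomorphism $\Hom(O,G)\cong\Hm^0(Y,O^\vee\otimes G)$.
Its composite with the canonical map $c:\Hm^0(Y,O^\vee\otimes G)\to\Hom(O,G)$ is a scalar, by Yoneda and since $\operatorname{End}(O)=\EE$.
This scalar is non-zero, as one sees by taking for $G$ a suitable shift of $\delta_y$ with $y$ general.
Hence $\mathrm{id}_O$ lies in the image of~$c$.
This means that, analytically locally, $\mathrm{id}_O$ factors through a finite sum of shifts of the constant sheaf.
The claim follows.
\end{proof}

\begin{notn}
For every variety $S$ define
\[
R:\D(S\times Y)\to\D(S),\qquad RF=\pr_*(F\otimes a^*O^\vee).
\]
As $Y$ is proper and $O$ is locally constant, $R$ commutes with the four direct and inverse image functors along morphisms of bases, with $-\otimes L$, and with nearby cycles.
Over a point we have $\Hm^q(RG)=\Hm^q(X,\Psi G)$ naturally in~$G$.
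In particular $R$ is an equivalence from $\gen{P_x}$ to $\D(\mathrm{pt})$ which sends $P_x$ to~$\EE$.
\end{notn}

\begin{lem}\label{lem:euler}
The point $x$ is determined by the stalkwise Euler characteristic of~$P_x$, or equivalently by the characteristic cycle $\CC(P_x)$.
\end{lem}
\begin{proof}
The space $\Hom^*(G,P_x)$ is dual to $\Hm^*(Y,G\otimes P_x^\vee[2n])$, so its Euler characteristic depends only on the stalkwise Euler characteristic of~$G$.
For $G=P_{x'}$ it is $1$ if $x'=x$ and $0$ otherwise.
\end{proof}

\begin{lem}\label{lem:orthogonal}
Let $F\in\D(S\times Y)$ and $x\in X$.
\begin{enumerate}[(a)]
\item If $\Hom^*(F_s,P_x)=0$ for all $s$ then the stalk of $\Psi a_!F$ at $x$ vanishes.
\item If $\Hom^*(P_x,F_s^!)=0$ for all $s$ then the costalk of $\Psi a_*F$ at $x$ vanishes.
\end{enumerate}
\end{lem}
\begin{proof}
The complexes $\pr_*\sHom(F,a^!P_x)$ and $\pr_*\sHom(a^*P_x,F)$ have global cohomology $\Hom^*(a_!F,P_x)$ and $\Hom^*(P_x,a_*F)$.
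Their costalks at $s$ have cohomology $\Hom^*(F_s,P_x)$ and $\Hom^*(P_x,F_s^!)$.
\end{proof}

\begin{defn}
For a variety $S$ and a map of sets $g:S\to X$, let
\[
\cC_g(S)=\{F\in\D(S\times Y)\mid F_s\in\gen{P_{g(s)}}\text{ for all }s\in S\}.
\]
This is a thick subcategory, stable under tensoring with~$\D(S)$.
A \emph{family of points} over $S$ is a pair $(K,g)$ with $K\in\cC_g(S)$ and $RK\cong\EE_S$.
Then $K_s\cong P_{g(s)}$ for all~$s$.
\end{defn}

\begin{lem}\label{lem:ff}
Let $F\in\cC_g(S)$, and let $G\in\D(S\times Y)$ satisfy $G_s^!\in\gen{P_{g(s)}}$ for all~$s$.
Then $R:\Hom(F,G)\to\Hom(RF,RG)$ is bijective.
\end{lem}
\begin{proof}
The maps $\Hom(F\otimes L,G)\to\Hom(RF\otimes L,RG)$, for $L\in\D(S)$, come from a morphism $\pr_*\sHom(F,G)\to\sHom(RF,RG)$.
On costalks it induces the bijections $\Hom^*(F_s,G_s^!)\to\Hom^*(RF_s,RG_s^!)$, so it is invertible.
\end{proof}

We will use two results of Gallauer~\cite[Proposition~3.1 and Theorem~4.8]{Ga}.
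For $S$ irreducible, the colimit of the categories $\D(V)$ over the dense open subsets $V\subseteq S$ has no non-zero proper thick tensor ideal.
For any~$S$, a thick tensor ideal of $\D(S)$ which contains an object $L$ with $\Supp L=S$ is all of~$\D(S)$.

\begin{lem}\label{lem:generic}
Let $S$ be irreducible and let $F\in\cC_g(S)$ have non-zero general fibre.
Over a dense open subset of $S$ there is a locally trivial family of points $(K,g)$ with $F\cong K\otimes RF$.
\end{lem}
\begin{proof}
Every complex is locally trivial over a dense open subset.
So Lemma~\ref{lem:ff} shows that $R:\operatorname{colim}_V\cC_g(V)\to\operatorname{colim}_V\D(V)$ is fully faithful.
Idempotents split in the source, hence the essential image is a thick tensor ideal.
It is non-zero, so $R$ is an equivalence.
Take for $K$ a preimage of the unit, and note that $F$ and $K\otimes RF$ have the same image.
\end{proof}

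\begin{lem}\label{lem:constructible}
Suppose that $\cC_g(S)$ contains an object $F$ all of whose fibres are non-zero.
Then preimages of constructible sets under $g$ are constructible.
If $g$ is injective, images of constructible sets are constructible, of the same dimension.
\end{lem}
\begin{proof}
Let $Z\subseteq X$ be closed, with dualizing complex~$\omega_Z$.
Then $g^{-1}(Z)$ is the set of $s$ with $\Hom^*(F_s,\Phi\omega_Z)\neq0$.
This is the set where $\pr_*\sHom(F,a^!\Phi\omega_Z)$ has non-zero costalk, so it is constructible.

Let $g$ be injective and $W\subseteq S$ locally closed.
Lemma~\ref{lem:orthogonal}(a) and the triangles $a_!(F|_{W\setminus s})\to a_!(F|_W)\to F_s$ show that $g(W)=\loc(a_!(F|_W))$, which is constructible.
Finally, a constructible set has dimension $>d$ if and only if it contains infinitely many disjoint constructible sets of dimension $\geq d$.
So $g$ preserves dimensions.
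\end{proof}

\subsection{Isotopies}\label{sec:isotopies}

Fix projective embeddings of $X$ and~$Y$.
A finite tuple of homogeneous polynomials partitions $Y$ according to which of them vanish.
Letting the coefficients vary gives countably many affine spaces $M_i$ with partitions $\Sigma^i$ of $M_i\times Y$.
Every object of $\D(Y)$ is $\Sigma^i_m$-constructible for some $i$ and some $m\in M_i$.

\begin{prop}\label{prop:isotopy}
Let $S$ be irreducible and let $\Sigma$ be a finite partition of $S\times Y$ into locally closed subsets.
There is a smooth dense open $S^\circ\subseteq S$, over which $\Sigma$ is locally trivial, such that transport along paths in $S^\circ$ preserves the class of objects $\{P_x\mid x\in X\}$.
\end{prop}
\begin{proof}
Let $\mathcal H$ be the variety of $n$-tuples $h=(H_1,\dots,H_n)$ of hyperplanes, and put
\[
N_h=\bigoplus_{c=1}^n\EE_{X\cap H_1\cap\dots\cap H_c}\in\D(X).
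\]
For a fixed $G\in\D(X)$ and general~$h$ we have
\begin{equation}\label{eq:test}
\Hom^*(N_h,G)=0\iff\Supp G\text{ is finite}.
\end{equation}
Indeed, a finite support is missed by~$H_1$.
If the support has dimension $c>0$, then $H_1\cap\dots\cap H_c$ meets its closure transversally in finitely many general points, each of which contributes a non-zero summand.

For each $h$ choose $m(h)\in\coprod_iM_i$ such that $\Phi N_h$ is constructible for the corresponding partition.
As $\C$ is uncountable, there is an $i$ for which $\{h\mid m(h)\in M_i\}$ is dense in~$\mathcal H$.
So there is an irreducible closed $W\subseteq\mathcal H\times M_i$ which dominates $\mathcal H$ and in which the points $(h,m(h))$ are dense.
The common refinement of $\Sigma^i$ and $\Sigma$ is locally trivial over a dense open $\Omega\subseteq W\times S$.
Let $S^\circ$ be a smooth dense open subset of the image of $\Omega$ in $S$ over which $\Sigma$ is locally trivial.

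Let $F$ be obtained by transporting $P_x$ along a path from $s$ to $s'$ in~$S^\circ$.
Choose $w=(h,m(h))\in W$ such that $(w,s)$ and $(w,s')$ lie in~$\Omega$, and such that \eqref{eq:test} holds for both $\delta_x$ and $\Psi F$.
The set of $u\in S^\circ$ with $(w,u)\in\Omega$ is open and contains $s$ and~$s'$.
As $S^\circ$ is smooth and irreducible, the path can be moved into this set by a homotopy.
Along the new path, the constant family $\Phi N_h$ and the transported family are constructible for one and the same locally trivial partition.
Therefore
\[
\Hom^*(\Phi N_h,F)\cong\Hom^*(\Phi N_h,P_x)=0,
\]
and $\Psi F$ has finite support.
Since $O$ is locally constant we also have $\Hm^*(X,\Psi F)\cong\Hom^*(O,P_x)=\EE$, in degree zero.
So $\Psi F$ is a skyscraper~$\delta_{x'}$.
\end{proof}

\begin{prop}\label{prop:existence}
There is a locally trivial family of points $(K,g)$ over an irreducible variety~$S$ of dimension $n$ such that $g$ is injective with dense image.
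\end{prop}
\begin{proof}
By noetherian induction, each $M_i$ is a finite union of smooth irreducible subvarieties $M$ satisfying the conclusion of Proposition~\ref{prop:isotopy} for~$\Sigma^i$.
Fix such an~$M$.
To an analytic open $B\subseteq M$ attach the $\infty$-groupoid of pairs $(F,u)$ of the following kind: $F$ is a $\Sigma^i$-constructible complex on $B\times Y$ with all fibres of the form~$P_x$, and $u:a^*O\to F$ is a morphism which is non-zero on every fibre.
Derived $\infty$-categories of sheaves satisfy descent for open covers, so this is a sheaf on~$M$.
It is locally constant by Convention~\ref{notn:trivial} and Proposition~\ref{prop:isotopy}.
Its stalks are discrete, because composition with $u$ is a bijection $\Hom^*(P_x,P_x)\to\Hom^*(O,P_x)$.
It is therefore the sheaf of sections of a covering space $\widetilde M\to M$, which carries a tautological complex~$F$.

The fibre of $\widetilde M$ over $m$ is the set of $x$ for which $P_x$ is $\Sigma^i_m$-constructible.
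By Lemma~\ref{lem:euler} it embeds into the set of integer-valued functions on the finite set of connected components of the pieces of~$\Sigma^i_m$.
Monodromy acts on these functions by permuting the components.
Hence $\widetilde M$ has countably many connected components, each finite over~$M$.
By Riemann's existence theorem each component $S_1$ is a variety, and $F|_{S_1}\in\cC_{g_1}(S_1)$ for the evident map~$g_1$.
As $M$ and $S_1$ vary, the countably many sets $g_1(S_1)$ cover~$X$.

The equivalence relation $g_1(s)=g_1(s')$ is constructible, by Lemma~\ref{lem:euler} again.
By elimination of imaginaries in algebraically closed fields, its classes are the fibres of a map from $S_1$ to an affine space with constructible graph.
The image of this map is a finite union of irreducible varieties~$S$, each of which receives a finite surjective morphism from a subvariety of~$S_1$.
Pushing $F$ forward along it gives an object of $\cC_g(S)$ with non-zero fibres, where $g$ is now injective.

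By Lemma~\ref{lem:constructible}, the sets $g(S)$ form a countable cover of $X$ by constructible sets.
So one of them is dense, and then $\dim S=n$.
We conclude with Lemma~\ref{lem:generic}.
\end{proof}

\subsection{Limits}\label{sec:limits}

A priori $\Psi$ is not compatible with degenerations.
The next lemma gets around this by expressing a degeneration through morphisms in~$\D(Y)$.

\begin{lem}\label{lem:gysin}
Let $F\in\D(W\times Y)$ and $w\in W$.
Suppose that for a general hyperplane section $Z\subset X$ there is an open neighbourhood $V$ of $w$ such that, for all $z\in Z$,
\[
\Hom^*(F_v,P_z)=0\quad(v\in V\setminus w),\qquad\Hom^*(P_z,F_v^!)=0\quad(v\in V).
\]
Then $\loc(F_w)$ is finite.
\end{lem}
\begin{proof}
Put $G=\Psi F_w$ and let $i:Z\to X$ be a general hyperplane section.
The natural transformation $i^*[-2]\to i^!$ is invertible on~$G$, because $Z$ is transverse to a Whitney stratification adapted to~$G$.
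Consider the morphisms
\[
A_!=\Psi a_!(F|_V)\longrightarrow A_*=\Psi a_*(F|_V)\longrightarrow G.
\]
The fibre of their composite is $\Psi a_!(F|_{V\setminus w})$.
Lemma~\ref{lem:orthogonal} thus shows that $i^*A_!\to i^*G$ is invertible and that $i^!A_*=0$.
By naturality, the isomorphism
\[
i^*A_![-2]\longrightarrow i^*G[-2]\longrightarrow i^!G
\]
factors through $i^!A_*$.
So $i^*G=0$, and a constructible set which misses a general hyperplane is finite.
\end{proof}

\begin{rmk}\label{rmk:monodromy}
Let $f$ be a regular function, with zero locus $i$ and open complement~$j$, and let $L_\mu$ be the local system on $\Gm$ with monodromy $\mu\in\mathrm{GL}_r(\EE)$.
There is an exact triangle
\[
i^*j_*(F\otimes f^*L_\mu)\longrightarrow\psi_fF\otimes\EE^r\xrightarrow{\ \tau\otimes\mu-1\ }\psi_fF\otimes\EE^r,
\]
where $\tau$ is the monodromy of the nearby cycles.
Suppose that $\mu^{-1}$ is the companion matrix of the minimal polynomial of~$\tau$.
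Then $\tau\otimes\mu-1$ is not invertible on $H\otimes\EE^r$ for any non-zero finite-dimensional $\EE[\tau]$-module~$H$.
\end{rmk}

\begin{prop}\label{prop:curve}
Let $T$ be a smooth connected projective curve and $(K,g)$ a family of points over a dense open $j:T^\circ\to T$.
Assume that $g$ has finite fibres and that its image is a cofinite subset of an irreducible closed curve $C\subset X$.
Then for every $t\in T$ the nearby cycles $\psi_tK$ are isomorphic to $P_x$ for some $x\in C$, and every $x\in C$ occurs in this way.
\end{prop}
\begin{proof}
We may shrink $T^\circ$ freely, so assume that $K$ is locally trivial and $t\notin T^\circ$.
For a local system $L$ on $T^\circ$ put $F=j_*(K\otimes L)$.
There is an exact triangle
\begin{equation}\label{eq:boundary}
a_!(K\otimes L)\longrightarrow a_*(K\otimes L)\longrightarrow\bigoplus_{u\in T\setminus T^\circ}F_u .
\end{equation}
By Lemma~\ref{lem:orthogonal} the first two terms have location in~$C$, hence so does~$F_t$.
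If the hyperplane section $Z$ does not contain $C$ then $g^{-1}(Z)$ is finite.
As $F^!_t=0$, Lemma~\ref{lem:gysin} shows that $\loc(F_t)$ is finite.

Now take $L=f^*L_\mu$, with $f$ a local coordinate at $t$ and $\mu$ as in Remark~\ref{rmk:monodromy}.
Applying $\Psi$ to the triangle of that remark and taking stalks gives $\loc(\psi_tK)=\loc(F_t)$.
Since $R\psi_tK\cong\psi_tRK\cong\EE$, we get $\psi_tK\cong P_x$ with $x\in C$.

Conversely, let $x\in C$, and shrink $T^\circ$ so that $x\notin g(T^\circ)$.
If $x$ does not occur then \eqref{eq:boundary} with $L=\EE$ shows that $\Psi a_*K$ has zero stalk at~$x$.
Consider the class
\[
1\in\Hm^0(T^\circ,RK)=\Hm^0(X,\Psi a_*K).
\]
For $u\in T^\circ$ its image under $\Psi a_*K\to\Psi K_u\cong\delta_{g(u)}$ is non-zero, so its germ at $g(u)$ is non-zero.
The set where this germ is non-zero is closed in the analytic topology.
It therefore contains~$x$, a contradiction.
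\end{proof}

To compare limits along different curves we use characteristic cycles.

\begin{lem}\label{lem:cycles}
Let $S$ be irreducible and $K\in\D(S\times Y)$.
After shrinking $S$, there are a projective variety $\overline S$ containing $S$ as a dense open subset, and cycles $\gamma_b$ on $T^*Y$ for $b\in\overline S$, with the following properties.
\begin{enumerate}[(a)]
\item $\gamma_s=\CC(K_s)$ for $s\in S$, and the relation $\gamma_b=\gamma_{b'}$ is constructible.
\item Let $\beta:T\to\overline S$ be a morphism from a smooth connected curve, and let $F$ be a complex over a dense open subset of $T$ with $\CC(F_u)=\gamma_{\beta(u)}$ for general~$u$.
Then $\CC(\psi_tF)=\gamma_{\beta(t)}$ for all $t\in T$.
\end{enumerate}
\end{lem}
\begin{proof}
For general~$s$, the cycle $\CC(K_s)$ is the fibre of a fixed integer combination of subvarieties of $S\times T^*Y$, namely relative conormal varieties of strata.
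After shrinking $S$, their closures in $S\times\PP(T^*Y\oplus\cO)$ are flat and define a morphism from $S$ to a product of Hilbert schemes.
Let $\overline S$ be a projective compactification to which this morphism extends.
Define $\gamma_b$ as the same combination of the fibres at $b$ of the extended flat families, restricted to $T^*Y$.
Then (a) holds.
Part~(b) is the specialization theorem $\CC(\psi_tF)=\lim_{u\to t}\CC(F_u)$ of Sabbah and Ginzburg~\cite{Sa,Gi}.
\end{proof}

\section{Representability}\label{sec:representability}

We now prove Theorem~\ref{thm:main}.
We find $X'$ in Section~\ref{sec:automorphism} and the kernel in Section~\ref{sec:kernel}.
Its invertibility is shown in Section~\ref{sec:invertible}.

\subsection{The field automorphism}\label{sec:automorphism}

Let $(K_S,g)$ be the family of Proposition~\ref{prop:existence}, and choose $S\subseteq\overline S$ and $\gamma$ as in Lemma~\ref{lem:cycles}.

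\begin{prop}\label{prop:homeo}
After shrinking $S$, the map $g$ is a homeomorphism onto an open subset of~$X$.
\end{prop}
\begin{proof}
Let $T^\circ\subseteq S$ be a smooth irreducible locally closed curve, with smooth compactification $\beta:T\to\overline S$.
By Lemma~\ref{lem:constructible}, $g(T^\circ)$ is a one-dimensional constructible set which does not contain two disjoint infinite constructible sets.
After shrinking $T^\circ$ it is thus cofinite in an irreducible closed curve~$C$, and Proposition~\ref{prop:curve} applies.
If $\beta(t)\in S$ then $\psi_tK_S\cong P_{g(\beta(t))}$, by local triviality.

Let $Z\subseteq X$ be closed, and suppose that $s\in S$ lies in the closure of the constructible set $g^{-1}(Z)$ but not in that set.
Choose $T^\circ\subseteq g^{-1}(Z)$ with $s\in\beta(T)$.
Then $g(s)\in C\subseteq Z$, which is absurd.
So $g$ is continuous.

Let $S_\partial$ be the set of $s\in S$ such that $\gamma_s=\gamma_b$ for some $b\in\overline S\setminus S$.
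Here $b$ determines~$s$, by Lemma~\ref{lem:euler}.
So $S_\partial$ is constructible of dimension $<n$, and $g(S\setminus S_\partial)$ contains a dense open $U\subseteq X$.
It remains to show that $g(W)\cap U$ is closed in $U$ for every closed $W\subseteq S$.

Suppose that $x\in U$ lies in the closure of the constructible set $g(W)$ but not in~$g(W)$.
There is an irreducible closed curve through $x$ almost all of whose points lie in~$g(W)$.
It is the curve $C$ attached to some $T^\circ\subseteq W$.
By Proposition~\ref{prop:curve} we have $P_x\cong\psi_tK_S$ for some $t\in T$, and then $\gamma_{g^{-1}(x)}=\gamma_{\beta(t)}$.
As $g^{-1}(x)\notin S_\partial$, the point $\beta(t)$ lies in~$S$, hence in~$W$.
So $x=g(\beta(t))\in g(W)$, a contradiction.
\end{proof}

We can now apply the following extension of the main theorem of~\cite{KLOS}.

\begin{thrm}[{Castle--O'Gorman~\cite[Theorem~1.4]{CO}}]
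Every Zariski homeomorphism between irreducible normal quasi-projective complex varieties of dimension at least two is the conjugation by an automorphism of~$\C$, followed by an isomorphism of complex varieties.
\end{thrm}

\begin{notn}
Thus $g$ is an open immersion of schemes, semilinear for an automorphism of~$\C$.
Let $X'$ be the scheme $X$ with its structure morphism twisted so that $g:S\to X'$ is a morphism of complex varieties, and regard $S$ as an open subset of~$X'$.
We identify the points and the Zariski topologies of $X$ and~$X'$; their analytic topologies may differ.
For a subvariety $U\subseteq X'$ we write $\cC(U)$ for the category attached to the inclusion map.
\end{notn}

\begin{lem}\label{lem:all-curves}
Let $h:T\to X'$ be a non-constant morphism from a smooth connected projective curve, and let $(K,h)$ be a family of points over a dense open subset of~$T$.
Then $\psi_tK\cong P_{h(t)}$ for all $t\in T$.
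\end{lem}
\begin{proof}
After modifying $\overline S$ and pulling back~$\gamma$, we have a birational morphism $\pi:\overline S\to X'$.
We claim that $\gamma_b=\CC(P_{\pi(b)})$ for all $b\in\overline S$.

Choose a non-constant morphism $\beta:T_1\to\overline S$ from a smooth connected projective curve which meets~$S$, and a point $t_1$ with $\beta(t_1)=b$.
By Proposition~\ref{prop:curve} and Lemma~\ref{lem:cycles}, $\gamma_b=\CC(P_x)$ for some $x\in\pi\beta(T_1)$.
By Lemma~\ref{lem:euler}, $x$ does not depend on the choice of~$\beta$.
Suppose that $x\neq\pi(b)$.
Blow up $X'$ at the image of~$t_1$, then blow up the result at the image of~$t_1$, and so on.
As long as the rational map to $\overline S$ is undefined at that image, each step lowers the order of its base ideal along $T_1$ at~$t_1$.
We thus reach a smooth projective variety~$X''$, isomorphic to $X'$ near~$x$, and a point at which $X''\dashrightarrow\overline S$ is defined with value~$b$.
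A general complete intersection curve through this point meets $S$ and misses~$x$.
Taking it as $T_1$ gives a contradiction, which proves the claim.

By Proposition~\ref{prop:curve}, $\psi_tK\cong P_x$ for some~$x$.
Replacing $T$ by a finite cover does not change this object, so we may assume that $h$ lifts to~$\overline S$.
The claim and Lemma~\ref{lem:cycles}(b) give $\CC(P_x)=\CC(P_{h(t)})$, so $x=h(t)$.
\end{proof}

\subsection{The kernel}\label{sec:kernel}

The main step is to pass from curves to bases of any dimension.

\begin{prop}\label{prop:stability}
Let $j:U\to X'$ be a locally closed immersion.
Then $j_*\cC(U)\subseteq\cC(X')$.
\end{prop}
\begin{proof}
We use induction on $d=\dim U$, the case $d=0$ being clear.
Let $F\in\cC(U)$ and let $j_0:U_0\to U$ be dense and open.
If the statement holds for $F|_{U_0}$, then the cone of $F\to j_{0*}j_0^*F$ lies in $\cC(U)$ and is supported in smaller dimension, so the statement holds for~$F$.
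By Lemma~\ref{lem:generic} we may therefore assume that $U$ is irreducible and carries a locally trivial family of points $K_U\in\cC(U)$.
It suffices to show that
\[
F(L):=j_*(K_U\otimes L)\in\cC(X')\qquad\text{for all }L\in\D(U).
\]
Note that $RF(L)\cong j_*L$, and that $F(L)^!_v\in\gen{P_v}$ for all~$v$, this object being zero for $v\notin U$.
Let $W$ be the closure of $U$ and fix $w\in W\setminus U$.
We must prove that $\loc(F(L)_w)\subseteq\{w\}$.

If $d=1$ then $F(L)_w$ is a sum, over the points $t$ above $w$ in the normalization of~$W$, of fibres of endomorphisms of $\psi_tK_U\otimes\psi_tL$.
We conclude with Lemma~\ref{lem:all-curves}.
From now on let $d\geq2$.

\emph{Step 1: the location is finite.}
Let $f$ be a non-constant function on an affine open subset of~$W$.
By generic base change, the formation of $j_*(K_U\otimes L)$ commutes with restriction to all but finitely many fibres of~$f$.
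By induction, $F(L)_v\in\gen{P_v}$ for all $v$ in such a fibre.
Letting $f$ run through coordinates on the members of a finite affine cover, we see that $F(L)_v\in\gen{P_v}$ for all but finitely many $v\in W$.
A general hyperplane section $Z\subset X$ is closed in $X'$ and misses~$w$.
So Lemma~\ref{lem:gysin} applies, and $\loc(F(L)_w)$ is finite.

\emph{Step 2: the location contains no $z\neq w$.}
Consider the cohomological functor
\[
h^q(L)=\Hm^q\big((\Psi(F(L)_w))_z\big)
\]
on $\D(U)$.
By Step~1 it is, naturally in~$L$, a direct summand of
\[
\Hm^q(X,\Psi(F(L)_w))=\Hm^q(j_*L)_w .
\]
It suffices to prove that $h^q(L)=0$ for all $q$ when $L$ is a sheaf.
This is clear for $q<0$.

Let $e\in h^0(L)$, viewed as the germ at $w$ of a section of~$L$.
For a closed curve $C\subset U$ we have $h^0(L|_C)=0$, by the case $d=1$.
So $e$ restricts to zero on every such~$C$.
If $e$ were non-zero, there would be a stratum of $L$ and an analytic branch of its closure at $w$ along which $e$ is nowhere zero on the stratum.
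The stratum contains an algebraic curve approaching $w$ inside that branch, a contradiction.
Hence $h^0$ vanishes on sheaves.

For $q>0$ we use Nori's theorem that $\D(V)$ is the bounded derived category of the abelian category of constructible sheaves, for every variety~$V$~\cite[Theorem~3(b)]{No}.
Represent $j_*L$ by a complex of constructible sheaves and let $A$ be its sheaf of $q$-cycles.
The morphism $A[-q]\to j_*L$ is surjective on~$\Hm^q$.
Its adjoint is a Yoneda class in $\operatorname{Ext}^q(j^*A,L)$, so it is killed by a monomorphism $L\to L'$ of constructible sheaves.
It follows that $\Hm^q(j_*L)\to\Hm^q(j_*L')$ is zero, and therefore so is $h^q(L)\to h^q(L')$.
Thus $h^q(L)$ is a quotient of $h^{q-1}(L'/L)$, and we conclude by induction on~$q$.
\end{proof}

\begin{prop}\label{prop:kernel}
The functor $R:\cC(X')\to\D(X')$ is an equivalence.
If $K\in\cC(X')$ satisfies $RK\cong\EE_{X'}$, then $\Phi_K$ is an equivalence and $\Phi_K(\delta_x)\cong P_x$ for all $x\in X'$.
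\end{prop}
\begin{proof}
For $F\in\cC(X')$ and $j:X'\setminus x\to X'$ there is an exact triangle
\[
F_x^!\to F_x\to(j_*j^*F)_x .
\]
So $F_x^!\in\gen{P_x}$ by Proposition~\ref{prop:stability}, and $R$ is fully faithful by Lemma~\ref{lem:ff}.
Its essential image is a thick tensor ideal.
By Proposition~\ref{prop:stability} applied to~$K_S$, this ideal contains the direct image of~$\EE_S$, all of whose stalks are non-zero.
By Gallauer's theorem it is all of $\D(X')$.

We have $\Phi_K(\delta_x)=K_x\cong P_x$.
For $L\in\D(X')$, the map induced by $\Phi_K$ factors as
\[
\Hom^*(\delta_x,L)\longrightarrow\Hom^*\big(P_x,(K\otimes L)^!_x\big)\longrightarrow\Hom^*\big(P_x,a_*(K\otimes L)\big).
\]
The first arrow is bijective because $K\otimes-$ is quasi-inverse to~$R$.
The second is bijective by Lemma~\ref{lem:orthogonal}(b), applied over $X'\setminus x$.
The functor $\Phi_K$ has the right adjoint $\pr_*\sHom(K,a^!-)$, and we have just seen that the unit is invertible on all costalks.
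So $\Phi_K$ is fully faithful.
An object $G$ killed by the right adjoint satisfies $\Hom^*(P_x,G)=0$ for all~$x$.
Then all costalks of $\Psi G$ vanish and $G=0$.
Hence $\Phi_K$ is an equivalence.
\end{proof}

\subsection{Invertibility}\label{sec:invertible}

We write $\SSupp$ for the singular support and $\phi$ for vanishing cycles.
We will use Massey's formula~\cite[Theorem~3.4]{Ma}: for a constructible complex $F$ and a regular function $h$ on a smooth variety,
\begin{equation}\label{eq:massey}
\overline{\Supp\phi_hF}=\{v\mid h(v)=0,\ d_vh\in\SSupp(F)\}.
\end{equation}

\begin{lem}\label{lem:acyclic}
Let $T$ and $V$ be smooth and $F\in\D(T\times V)$.
Suppose that $F$ is \emph{acyclic over~$T$}, meaning that $F\otimes j_*L\to j_*(j^*F\otimes L)$ is invertible for all open $j:U\to T$ and $L\in\D(U)$.
Then $\SSupp(F)$ contains no covector $(\xi,0)$ with $\xi\neq0$.
\end{lem}
\begin{proof}
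Write $\xi=d_tf$, where $f$ is a regular function without critical points on a neighbourhood of~$t$, and $f(t)=0$.
For $L=f^*L_\mu$, Remark~\ref{rmk:monodromy} turns the hypothesis into the statement that $\tau\otimes\mu-1$ is invertible on $\phi_fF\otimes\EE^r$.
As this holds for all~$\mu$, we get $\phi_fF=0$.
Now apply~\eqref{eq:massey}.
\end{proof}

\begin{prop}\label{prop:invertible}
The kernel $K$ of Proposition~\ref{prop:kernel} is invertible, and its inverse $K'$ is the transpose of $K^\vee[2n]$.
For $(\xi,\eta)\in\SSupp(K)$ we have $\xi=0$ if and only if $\eta=0$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:stability}, $K\otimes j_*L\to j_*(j^*K\otimes L)$ is a morphism in $\cC(X')$.
It is inverted by~$R$, so $K$ is acyclic over~$X'$.
Thus $\eta=0$ implies $\xi=0$.

Let $T$ be smooth, and let $\Phi_K^T:\D(T\times X')\to\D(T\times Y)$ be the transform with parameters in~$T$.
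For $F\in\D(T\times X')$, the pull-backs of $F$ and $K^\vee$ to $T\times X'\times Y$ have no non-zero singular covector in common.
Hence $K\otimes F\cong\sHom(K^\vee,F)$ there~\cite[Proposition~5.4.14]{KS}, and it follows that $\Phi^T_{K'}$ is left adjoint to~$\Phi_K^T$.
Both functors commute with restriction to points of~$T$.
So does the counit, which is built from the evaluation $K^\vee\otimes K\to\EE$ and the trace map of~$Y$.
Over a point the functors are equivalences.
So the counit is invertible and $\Phi^T_{K'}$ is conservative, and the two functors are inverse equivalences.
Applying this to the constant sheaves on the diagonals, with $T=X'$ and $T=Y$, shows that $K$ and $K'$ are inverse kernels.

The transpose of $K$ is then invertible as well.
It defines an equivalence $\D(Y\times Y)\to\D(Y\times X')$, with the first factor as parameter.
This equivalence commutes with $j^*$ and $-\otimes L$, and being an equivalence over every open subset it also commutes with~$j_*$.
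The constant sheaf on the diagonal is acyclic over the first factor, hence so is its image, the transpose of~$K$.
By Lemma~\ref{lem:acyclic}, $\xi=0$ implies $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K$ as in Propositions~\ref{prop:kernel} and~\ref{prop:invertible}, and put $\Theta=\Phi_K^{-1}\circ\Phi$.
Then $\Theta(\delta_x)\cong\delta_x$ for all~$x$, so $\Theta$ covers the identity of the scheme underlying $X$ and~$X'$.
\end{proof}

\begin{rmk}\label{rmk:RH}
Let $\EE=\C$ and let $X'$ be any conjugate of~$X$.
Regular holonomic $\mathcal D$-modules on $X$ and on $X'$ are the same objects.
The Riemann--Hilbert correspondence therefore gives a semilinear equivalence $\D(X)\simeq\D(X')$ which preserves skyscrapers, and twisting the coefficients makes it linear.
So for $\EE=\C$ and $\dim X\geq2$, the categories $\D(X)$ and $\D(Y)$ are equivalent \emph{if and only if} some conjugate of $X$ is related to $Y$ by an invertible kernel.
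\end{rmk}

\section{Non-monoidal reconstruction}\label{sec:reconstruction}

In this section we extract geometry from the kernel.
We prove Theorem~\ref{thm:cotangent} in Section~\ref{sec:cotangent} and Theorem~\ref{thm:reconstruction} in Section~\ref{sec:varieties}.

\begin{notn}
The hypotheses of Theorem~\ref{thm:reconstruction} are invariant under conjugation, so from now on we write $X$ for~$X'$.
Let $\Lambda=\SSupp(K)$, a conic Lagrangian subvariety of $T^*X\times T^*Y$, and define
\[
p:\Lambda\to T^*X,\quad(\xi,\eta)\mapsto\xi,\qquad\qquad q:\Lambda\to T^*Y,\quad(\xi,\eta)\mapsto-\eta .
\]
Both maps are proper, by Proposition~\ref{prop:invertible}.
The Liouville forms satisfy $p^*\theta_X=q^*\theta_Y$ on the smooth locus of~$\Lambda$.
\end{notn}

\subsection{The cotangent bundle}\label{sec:cotangent}

\begin{proof}[Proof of Theorem~\ref{thm:cotangent}]
Consider $N=\pr_{12}^*K\otimes\pr_{23}^*K'$ on $X\times Y\times X$, so that $\pr_{13*}N$ is the constant sheaf $\EE_\Delta$ on the diagonal.
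By Proposition~\ref{prop:invertible}, $N$ is a non-characteristic restriction of $K\boxtimes K'$.
Consequently
\[
\SSupp(N)=\{(\xi_1,\eta_1+\eta_2,\xi_2)\mid(\xi_1,\eta_1),(\xi_2,\eta_2)\in\Lambda,\ \eta_1,\eta_2\text{ over the same point of }Y\}.
\]
Equality holds here because external products and non-characteristic restrictions are perverse t-exact up to shift and compatible with characteristic cycles, and the cycles of perverse sheaves are effective~\cite[\S\S\,9.4, 10.3]{KS}.

As $\dim\Lambda=2n$, the map $p$ has finite fibres near a general covector $\xi\in T_x^*X$.
Choose regular functions $u,Q$ near $x$ such that $d_xu=\xi$, $Q(x)=0$, and $Q$ has a non-degenerate critical point at~$x$.
Put
\[
h(x_1,x_2)=u(x_1)-u(x_2)+Q(x_1).
\]
Near $(x,x)$, the complex $\pr_{13*}\phi_hN\cong\phi_h\EE_\Delta$ is a shifted skyscraper of rank one.
By~\eqref{eq:massey} and the choice of~$\xi$, the closure of the support of $\phi_hN$ is finite over a neighbourhood of $(x,x)$.
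So each stalk of the direct image is the sum of the stalks above it, and this support is a single point $(x,y,x)$.
On the other hand, by \eqref{eq:massey} again, it contains $(x,y',x)$ precisely when $(\xi,\eta)\in\Lambda$ for some $\eta\in T_{y'}^*Y$.
Hence $p^{-1}(\xi)$ is non-empty and lies over a single point $y=\rho(\xi)$ of~$Y$.
This defines a rational map $\rho:T^*X\dashrightarrow Y$.

Let $\Gamma$ be a component of $\Lambda$ which dominates~$T^*X$.
The symplectic forms agree on it, so it also dominates $T^*Y$, and $\rho$ is generically a submersion.
At a general point $\lambda\in\Gamma$, the identity $p^*\theta_X=q^*\theta_Y$ says that the value of $\theta_X$ at $p(\lambda)$ is the pull-back of the covector $q(\lambda)$ under~$d\rho$.
Thus $p(\lambda)$ determines $q(\lambda)$, by a rule which does not depend on~$\Gamma$.
So $\Gamma$ is unique, and $p|_\Gamma$ is birational.
By symmetry $q|_\Gamma$ is birational too, and $\Gamma$ is the graph of the required map~$\chi$.
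\end{proof}

\begin{exa}\label{exa:radon}
Let $V$ be a vector bundle on a smooth projective variety~$T$.
The constant sheaf on the complement of the incidence divisor in $\PP(V)\times_T\PP(V^\vee)$, extended by zero, is an invertible kernel.
This is a well-known variant of the Radon transform, cf.~\cite{Br,DE}.
For $V=\cO\oplus\cO\oplus\cO(1)$ on $\PP^1$, one of the two bundles is the blow-up of $\PP^3$ along a line, which is Fano.
The other is a small resolution of the nodal quadric threefold, which is not.
So the literal analogue of the theorem of Bondal--Orlov is false.
\end{exa}

\subsection{The variety}\label{sec:varieties}

From now on $p$ and $q$ denote the induced maps on the normalization of~$\Gamma$.
They are projective and birational with smooth targets, so their fibres are rationally chain connected.
Let $I\subset T^*X$ be the indeterminacy locus of~$\chi$.
It is conic of codimension at least two.
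Outside $I$ the map $\chi$ is symplectic, hence \'etale, hence an open immersion.
The same applies to $\chi^{-1}$, so $\chi$ is an isomorphism in codimension one.
If it is an isomorphism then it identifies the zero sections, and $X\cong Y$.

We identify line bundles on a variety with their pull-backs to its cotangent bundle.
Let $H$ be very ample on~$Y$, and let $A$ be the line bundle on $X$ which corresponds to it under~$\chi$.

\begin{lem}\label{lem:negative}
\begin{enumerate}[(a)]
\item The sections of $A$ on $T^*X$ generate it outside~$I$.
In particular, every complete irreducible curve in $T^*X$ of negative $A$-degree lies in~$I$.
\item Let $V_X,V_Y$ be the two cotangent bundles, or the complements of their zero sections.
If $\chi$ is not an isomorphism $V_X\to V_Y$, then some fibre of $q$ over $V_Y$ contains a curve of negative $p^*A$-degree.
\end{enumerate}
\end{lem}
\begin{proof}
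The sections of $H$ pull back to $T^*X\setminus I$ and extend across~$I$, which gives~(a).
For~(b) we work on $p^{-1}(V_X)=q^{-1}(V_Y)$.
There $p^*A\cong q^*H\otimes\cO(D)$, with $D$ exceptional for both maps, and $-D$ is $p$-nef.
If there is no curve as in the statement then $D$ is $q$-nef, and $D=0$ by the negativity lemma~\cite[Lemma~3.39]{KM}.
But $q^*H$ has positive degree on every curve contracted by~$p$, so $p$ contracts none.
Then $\chi:V_X\to V_Y$ is a proper open immersion, hence an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reconstruction}]
We assume $X\not\cong Y$ and reach a contradiction in each case.

\emph{Case (d).}
The variety $\Gamma$ is the conormal variety of its image $Z\subseteq X\times Y$.
By Proposition~\ref{prop:invertible}, $Z$ is also the preimage in $\Gamma$ of either zero section.
So $Z\to X$ and $Z\to Y$ are surjective with rationally chain connected fibres.
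If $\dim Z>n$, the fibres of $Z\to Y$ cover $X$ by rational curves.
Otherwise $Z$ is the graph of a birational map $f:X\dashrightarrow Y$, and $\chi$ is its cotangent lift.
The properness of $p$ and $q$ then says that the differentials of $f$ and $f^{-1}$ are bounded with respect to Hermitian metrics.
Both maps are therefore Lipschitz and extend everywhere, so $X\cong Y$.

\emph{Case (c).}
By Lemma~\ref{lem:negative}(b), $A$ is not nef.
As the Picard number is one, $A^{-1}$ is ample.
By Lemma~\ref{lem:negative}(a) we have $\Hm^0(X,\Sym^kT_X\otimes A)\neq0$ for some~$k$, necessarily positive.
So $T_X$ is big, cf.~\cite{HLS}.

\emph{Case (b), for $n\geq3$.}
By~(d) we may assume that $X$ is Fano.
If $X=\PP^n$ then $T_X$ is ample, so there is no complete curve in the complement of the zero section.
By Lemma~\ref{lem:negative}(b), $\chi$ is an equivariant isomorphism away from the zero sections.
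So $T_Y$ is ample too, and $Y\cong\PP^n$ by Mori's theorem~\cite{Mo}.

Otherwise $X\subset\PP^N$ has degrees $d_i\geq2$ with $\sum d_i\leq N$.
Its Picard number is one, so as in~(c) the bundle $A^{-1}$ is ample, and all complete curves in $T^*X$ lie in~$I$.
We show that they sweep out a divisor, by a construction of Hwang--Ramanan~\cite{HR}; see \cite{Hw} and \cite[V.4]{Ko} for the facts on lines and conics used here.
Let $x\in X$ be general.
On a free rational curve through~$x$, a covector at $x$ which kills the positive part of $T_X$ extends to a section of~$\Omega_X$, that is, to a complete curve in~$T^*X$.
If $\sum d_i=N$, a conic through $x$ has splitting type $\cO(2)\oplus\cO^{n-1}$ and gives a hyperplane of such covectors.
If $\sum d_i<N$, the lines through $x$ form a non-empty smooth complete intersection in $\PP(T_xX)$, cut out by equations of degree at least two.
The covectors obtained from these lines form the cone over its dual variety.
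This dual is a hypersurface, because the normal bundle twisted by $\cO(-1)$ is ample.
In both cases $I$ contains a divisor, which is absurd.

\emph{Case (a).}
We first show that $\chi$ is an isomorphism away from the zero sections.
If not, let $C$ be a curve as in Lemma~\ref{lem:negative}(b), in the fibre of $q$ over a non-zero covector.
This fibre is connected of positive dimension, so $p$ maps it into $I$ minus the zero section.
It therefore maps finitely to the projectivization $\PP(I)$, which has dimension at most one.
So the fibre is a curve, and $C$ is rational.
Let $f:\PP^1\to T^*X$ be the normalization of~$p(C)$.

We count deformations of $f$ by a version of Ran's bound~\cite{Ra}.
Let $\mathcal V$ be the total space of the extension of $\cO_X$ by $\Omega_X$ defined by an ample class in $\Hm^1(X,\Omega_X)$.
It has dimension five and trivial canonical bundle, so the space of morphisms $\PP^1\to\mathcal V$ has dimension at least five at~$f$.
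Every complete curve in $\mathcal V$ lies in~$T^*X$, since otherwise the extension would split on its normalization, where the ample class has positive degree.
By Lemma~\ref{lem:negative}(a), the deformations of $f$ lie in~$I$, and those near $f$ avoid the zero section.
They thus lie in the $\Gm$-bundle over a fixed rational curve in $\PP(I)$.
Over the normalization of that curve the bundle has degree zero, so it is trivial, and its complete curves are the constant sections.
This leaves at most $1+\dim\operatorname{Aut}(\PP^1)=4$ dimensions, a contradiction.

So $P=\PP(T^*X)\cong\PP(T^*Y)$ is a contact threefold with two $\PP^1$-bundle structures, both with Legendrian fibres.
If they share one fibre then they share all, and $X\cong Y$.
Otherwise fix $x\in X$ and consider the ruled surface $P_x\times_YP\to P_x$.
Its rulings map to infinitely many distinct Legendrian curves in~$P$, and a Legendrian curve is determined by its image in~$X$.
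So this rational surface of Picard number two surjects onto~$X$, contracting the diagonal section.
Hence $X$ is unirational of Picard number one, that is, $X\cong\PP^2$.
By symmetry $Y\cong\PP^2$, the final contradiction.
\end{proof}

\end{document}
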